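# The construction of Abbes and Saito along a valuation, and local uniformization in positive characteristic

Claude

*Autonomous unpublished manuscript*

## Introduction

Wild ramification of $\ell$-adic sheaves and irregularity of connections can both be read on a neighbourhood of the diagonal. Abbes and Saito dilate $X\times X$ so as to surround the diagonal by a tube of critical radius. This tube is a groupoid, and for that reason a sheaf becomes additive on its reduction [Sai09], [AS11]. Teyssier proved the corresponding linearity theorem for meromorphic connections, and showed that it persists at turning points [Tey14].

In characteristic $0$, turning points can be removed by blowing up [Ked11], [Moc11]. In characteristic $p$, already for an Artin–Schreier sheaf, the analogous task is to simplify a function $f$ modulo $p$-th powers. Here one meets the basic obstacle to resolution of singularities, the hypersurface $w^p=f$. Even the local form of resolution, Zariski's local uniformization, has remained open in dimension at least $4$.

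We apply the construction of Abbes and Saito to a valuation instead of a sheaf. We prove in this way that **every valuation of a function field over a perfect field of characteristic $p$ admits local uniformization**, and that finitely many given functions can be made monomial at the same time. This is Theorem 2.1.1. There is no condition on $p$ or on the dimension, and the function field is not extended.

The proof looks for a disc through the diagonal which is defined over the function field itself and which, prolonged slightly, changes the valuation. We call a valuation with such a disc *mobile* (1.3.1). In Section 5 we show that mobility lowers the dimension of the problem by one. A theorem of Temkin gives such a disc after a purely inseparable extension. Everything therefore comes down to passing from a field $L$ to $L(f^{1/p})$, which is Proposition 4.1.1.

The first difficulty is that a disc for $L$ may lift to a twisted form of a disc, such as $w^p=y+hy^p$. We deal with it through the group structure of tubes. The reduction of a tube which is a groupoid is a homogeneous space of a unipotent group (3.4.3). This is the analogue of additivity and linearity. If $L(f^{1/p})$ is not mobile, the relevant part of this group contains no affine line, and the tube is rigid (4.2.1).

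The second difficulty is that infinitely many tubes are needed to exhaust a valuation, and their limit need not be algebraic. Two finiteness statements, 3.4.2 and 6.3, control this limit. They allow us to carry a rigid tube along a uniformizing chart of $L$ up to its boundary, which forces the valuation to be Abhyankar (4.3). The facts on unipotent groups that we use are collected in Section 6.

## 1. Mobile valuations

### 1.1. Generalities

Let $k$ be a perfect field of characteristic $p>0$, assumed countable until 5.4. Unless stated otherwise, a valued field is an extension of $k$ with a real non-archimedean absolute value trivial on $k$. Apart from function fields, valued fields are complete and composita are completed.

We write $O_E$, $\tilde E$, $\hat E$ for the valuation ring, residue field and completion. For a normed space, $\operatorname{gr}W=\bigoplus_r W_{\le r}/W_{<r}$. For a finite tuple $s$, the Tate algebra of radius $r$ is $E\langle s/r\rangle$, and its completed fraction field is $E(s)_r$.

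Tensor products carry the tensor norm. For every $t<1$, a finite-dimensional normed space has a $t$-orthogonal basis adapted to any given flag. Such a basis stays $t$-orthogonal after extension of scalars. Hence base change commutes with subspaces, duals, and symmetric and exterior powers. Over a spherically complete field one can take $t=1$, so $\operatorname{gr}$ commutes with tensor products.

Ultraproducts are metric: bounded sequences modulo null sequences, along a non-principal ultrafilter on $\mathbf N$. They are spherically complete. The ultrapower of $E$ is written $E^*$.

**Definition 1.1.1.** An extension $E'/E$ of valued fields is *separable* if the norm of $E^{1/p}\otimes_EE'$ is multiplicative (see [Duc09]). It is *pure* if $E'$ embeds over $E$ into an ultrapower of $E$ along some ultrafilter. Equivalently, each $E'$-valued point of an affine Berkovich space over $E$ is a limit of $E$-points.

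Both properties are transitive, and pass to subextensions and ultraproducts. If $E$ is densely valued, $E(s)_r/E$ is pure. If $E'/E$ is pure and $F/E$ is arbitrary, then $E'\otimes_EF$ embeds into an ultrapower of $F$. Its norm is thus multiplicative and its fraction field is pure over $F$. In particular a pure extension is separable, and $\operatorname{gr}E'$ is a regular extension of $\operatorname{gr}E$.

Call $E$ *basic* if $|E^\times|=\mathbf R_{>0}$ and $E$ has a finite $p$-basis $u$ in $O_E$ which reduces to a $p$-basis of $\tilde E$. For basic fields we only use such $p$-bases. A spherically complete field with value group $\mathbf R_{>0}$ and finite $p$-degree is basic. An extension of a basic field is separable exactly when its residue extension is.

The Hasse derivatives with respect to $u$ have norm at most $1$. So $u\mapsto u+T$ defines *Taylor embeddings* $\iota_T$ of $E$ for $|T|<1$, with $|\iota_Ta-a|\le |T||a|$.

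**Lemma 1.1.2.** *Let $E_2/F$ be separable and $E_1/F$ arbitrary.*

1. *The norm of $E_1\otimes_FE_2$ is the maximum of the absolute values induced by the common extensions which are separable over $E_1$.*
2. *Let $E_1=E_2$. A norm on $W\otimes_FE_2$ is defined over $F$ if its two pull-backs agree over all these common extensions.*

*Proof.* If $(b_j)$ is $t'$-orthogonal in $E_2$ over $F$, then $(b_j^p)$ is $t'^p$-orthogonal. Expanding in such families and letting $t'\to1$ gives
$$\Big\|\sum a_ic_i^p\Big\|\ge t\max|a_i|\,\|c_i\|^p$$
for $c_i\in E_1\otimes E_2$ and $(a_i)$ a $t$-orthogonal family of $E_1$ over $E_1^p$. In particular the norm is power-multiplicative. The inequality is inherited by the seminorm $a\mapsto\lim_m\|ac^m\|/\|c\|^m$, for which $c$ is multiplicative and keeps its norm. By Zorn's lemma it holds for a multiplicative seminorm taking the value $\|c\|$ at $c$. This proves (1).

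In (2), the two pull-backs to $W\otimes E_2\otimes E_2$ agree by (1). Compute the norm of $\sum w_j\otimes b_j\otimes1$ in both ways. We get $\|\sum w_j\otimes b_j\|\ge t'\max\|w_j\||b_j|$. ∎

### 1.2. Points and balls

Let $L$ be a valued function field of transcendence degree $n$, in which $k$ is algebraically closed. Fix a finite set $S_0\subset L^\times$ lifting a transcendence basis of $\operatorname{gr}L$. Its size is the rational rank plus the residual transcendence degree. The field $L$ is *Abhyankar* if this size is $n$. We call $L$ *degenerate* if $[\hat L:\hat L^p]<p^n$.

A nondegenerate discretely valued $L$ is Abhyankar, since then $\hat L=\tilde L((t))$. In 1.2, 1.3 and Sections 3 and 4, $L$ is nondegenerate and densely valued. We put $\mathbb K=L^*$. It is basic, with a $p$-basis of $n$ elements.

A *point* over $E$ is an isometric $k$-embedding $y:L\to E$. It is *separable*, or *pure*, if $E/y(\hat L)$ is. It extends to $y^*:\mathbb K\to E^*$. The tautological point, over $\hat L$ or any extension of it, is denoted $x$. We use the ultrametric
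$$d(y,y')=\sup_{a\ne0}|y(a)-y'(a)|/|a|\le1.$$

Call $z\in L^n$ a system of *$t$-coordinates* if the monomials $z^I$, $0\le I_i<p$, are $t^{1/p}$-orthogonal over $\hat L^p$. Representatives of a $p$-basis of $\mathbb K$ give $t$-coordinates for every $t<1$. One may multiply the $z_i$ by $p$-th powers. Given $f\notin L^p$, one may take $z_1\in f+L^p$, because the distance from $f$ to $\mathbb K^p$ is attained.

For $q$ a power of $p$, the monomials with exponents less than $q$ are $t^{q/p}$-orthogonal over $\hat L^q$. Hence $|z^J\partial^{[J]}a|\le t^{-|J|}|a|$.

**Lemma 1.2.1.** *Let $y,y'$ be points over $E$, and let $z$ be $t$-coordinates.*

1. *If $|T_i|\le\epsilon|z_i|$ with $\epsilon<t$, then $y_T(a)=\sum y(\partial^{[J]}a)T^J$ is a point, and $d(y,y_T)\le\epsilon/t$.*
2. *If $d(y,y')<t^2$, then $y'=y_T$ with $T=y'(z)-y(z)$.*
3. *If $d(y,y')<1$ and $y$ is separable, or pure, then so is $y'$.*

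*Proof.* (1) is clear. In (2), the two points agree on $z$ and have distance $\delta<t$. Expanding in the $z^I$ gives $\delta\le t^{-1/p}\delta^p$, so $\delta=0$.

In (3), $y^*$ and $y'^*$ induce the same map on residue fields, which settles separability. If $y$ is pure, embed $E$ into an ultrapower of $\hat L$ and write $y'=y_T$ with $T=(T_j)$. Each $x_{T_j}$ is an automorphism of $\hat L$. Thus $y'$ differs from $y$ by an automorphism of the ultrapower. ∎

Let $y$ be a point over $E$, let $0<\rho<1$ and $F\in L\otimes_kE$. Put $\|F\|_{y,\rho}=\sup|F(y')|$, where $y'$ runs over the points over extensions of $E$ with $d(y,y')\le\rho$.

**Lemma 1.2.2.** *Let $y$ be a separable point over a basic field. Every $y'$ with $d(y,y')<1$ equals $\iota_T\circ y$ over some extension, with $|T|\le d(y,y')$. For $x:L\to\mathbb K$, this $T$ is unique.*

*Proof.* Pass to ultrapowers, and let $u$ be a $p$-basis of $\mathbb K$. By separability, $T\mapsto\iota_Ty^*(u)$ has surjective linear part modulo the maximal ideal. Hensel's lemma gives $T$ with $\iota_Ty^*(u)=y'^*(u)$. Equality and uniqueness follow as in 1.2.1(2). ∎

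So $\|F\|_{y,\rho}$ is the Gauss norm of $F(\iota_Ty)$ at radius $\rho$. For an arbitrary point $y$, apply the lemma to $x$ and change base along $y^*$. We see that $\|\cdot\|_{y,\rho}$ is multiplicative, commutes with base change, and satisfies
$$|F(y')-F(y)|\le\rho^{-1}d(y,y')\,\|F\|_{y,\rho}\qquad\text{if }d(y,y')\le\rho.\tag{1.2.3}$$

An *Abhyankar field over $\mathbb K$* is the completion of a finitely generated extension $B_0/\mathbb K$ whose residue extension is separable and has the same transcendence degree. By the stability theorem [Kuh10], $B_0$ is unramified over a Gauss field $\mathbb K(Z)$. So its completion is basic.

**Lemma 1.2.4.** *If $y$ is a separable point over an Abhyankar field, then $\|\cdot\|_{y,\rho}$ has residual transcendence degree $n$ on $L\otimes_k\mathbb K$.*

*Proof.* The norm is induced by the point $\iota_Ty$ over $\hat B_0(T)_\rho$. Move this point slightly, by 1.2.1, so that its coordinates lie in $B_0(T)$. By (1.2.3) the induced norm is unchanged. The fraction field of $L\otimes\mathbb K$ now embeds into an algebraic extension of $B_0(T)$, and equality in Abhyankar's inequality passes to subfields. ∎

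### 1.3. Discs

**Definition 1.3.1.** A *disc* is a homomorphism $\phi:L\to E\langle s/r\rangle$ whose centre $y=\phi|_{s=0}$ is a point, and such that $\|\phi(a)-y(a)\|<|a|$ for $a\ne0$. View $\phi$ as a point over $E(s)_r$. It is *interior* if $d(\phi,y)<1$, and *critical* otherwise. The field $L$ is *mobile* if it has a critical disc with pure centre.

One can always take $r=1$. One can also take a single variable, by putting $s_i=\lambda_is$ over the pure extension $E(\lambda)_1$.

**Lemma 1.3.2.** *Let $A\supset S_0$ be a finitely generated algebra with fraction field $L$. Let $\phi:A\to E\langle s/r\rangle$ be a homomorphism in one variable, centred at a point $y$. Suppose that $\|\phi(a)-y(a)\|<|a|$ on $S_0$ and that $\phi$ is not isometric. Then there is a largest radius $r_0$ at which $\phi$ is isometric. We have $0<r_0<r$, and at radius $r_0$ the map $\phi$ is a critical disc.*

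*Proof.* At a small radius $\phi=y_{T(s)}$, so $r_0>0$. At radius $r_0$, the leading form of $\phi(a)$ is a polynomial in $s$. It is algebraic over the leading forms of $\phi(S_0)$, which are constant. So it is constant, and $\phi$ extends to a disc. If this disc were interior, it would be $y_{T(s)}$ with $T$ convergent slightly beyond $r_0$. It would then be isometric beyond $r_0$. ∎

### 1.4. The property LU

Here $L$ is any valued function field. A *chart* is a regular local ring $(R,\mathfrak m)$ together with a part $z_1,\dots,z_d$ of a regular system of parameters. We require $R$ to be essentially of finite type over $k$, with fraction field $L$, and dominated by $O_L$. An element is *monomial* if it is a unit times a Laurent monomial in $z$.

Let $A\subset L$ be a subalgebra, and let $\mathcal M$ be the group generated by its monomial elements. The chart is *adapted to $A$* if $\mathcal M$ contains the $z_i$, and the local subring generated by $\mathcal M\cap R$ maps onto $R/\mathfrak m^2$. Inverting a monomial element of $A$ does not change $\mathcal M$.

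**Definition 1.4.1.** The field $L$ has *property LU* if, for every finitely generated $A$ with fraction field $L$ and every finite $S\subset A\setminus0$, some chart adapted to $A$ makes $S$ monomial.

Given finitely many Laurent monomials of absolute value at most $1$, regular subdivision of cones gives a basis $z'$ of the lattice of monomials with $|z'_i|\le1$, in which they and the $z_i$ have non-negative exponents. The localization of $R[z']$ is again a chart, with parameters the $z'_i$ of absolute value less than $1$. We call it a *toric modification*. It stays adapted to $A$.

## 2. The main theorem

### 2.1. Statement

**Theorem 2.1.1.** *Let $k$ be any perfect field of characteristic $p>0$, let $K/k$ be finitely generated, and let $O\supset k$ be a valuation ring of $K$, of any rank. Let $S\subset O\setminus 0$ be finite. There is a regular local ring $R$, essentially of finite type over $k$, with fraction field $K$ and dominated by $O$, such that each element of $S$ is a unit times a monomial in one regular system of parameters of $R$.*

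Take for $S$ the generators of an affine model on which $O$ is centred. The theorem then says that this model is dominated by a birational model which is regular at the centre of $O$.

### 2.2.

Zariski proved local uniformization in characteristic $0$ [Zar40]. In characteristic $p$ it is due to Abhyankar for surfaces [Abh56], and to Cossart and Piltant for threefolds [CP08]. In any dimension it holds after a finite extension of the function field [dJ96], [KK09], which can be taken purely inseparable [Tem13]. Proofs of resolution have been announced, for instance in [Tia26]; we do not use them. The problem is listed as open above dimension $3$ in [KK26].

We use the following three results.

* **(A)** [KK05, Theorem 1.1]. An Abhyankar valuation over a perfect field dominates a regular local model whose regular parameters have multiplicatively independent absolute values.
* **(B)** [Tem13, Section 3]. Consider a point of type 1 or 4 on a smooth analytic curve in characteristic $p$. After a finite purely inseparable extension of the ground field, it has a neighbourhood isomorphic to a disc over a finite extension of that field.
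* **(C)** [NS14, Theorem 1.2]. The statement of 2.1.1 for all valuations of rank one implies it for all valuations.

### 2.3.

Several ingredients have precedents. The use of the groupoid structure of a dilatation comes from [Sai09] and [AS11]. Moving a valuation by generic translations is used in [HL16]. Anisotropic $p$-polynomials go back to Tits, see [Oes84]. Lemma 6.2 is an elementary case of the compactness phenomena in [GGM14]. Proposition 3.4.2 is a form of the optimal approximation property of [vdDK02], and we prove it by Anderson's contraction argument [And00].

Theorem 2.1.1 is local. We obtain neither a global resolution nor a global clean model for $\ell$-adic sheaves.

## 3. Tubes

### 3.1. Definitions and notation

Let $U$ be a multiplicative norm on $L\otimes_kL$ which induces the given absolute value on both factors. For a point $\xi$ over $E$, let $U(\xi)$ be the norm on $L\otimes_kE$ obtained by base change along $\xi$ on the second factor.

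**Definition 3.1.1.** The norm $U$ is a *tube* if:

1. its completed fraction field is pure over each of the two copies of $\hat L$;
2. $U(x)$ has residual transcendence degree $n$ over $\mathbb K$;
3. $\operatorname{gr}(L\otimes1)\subset\operatorname{gr}(1\otimes L)$.

By (1), $U(\xi)$ is multiplicative. It defines a point $\eta$ over a pure extension $E(\eta)$ of $E$, its *generic point*. If $\xi$ is separable, or pure, so is $\eta$. We write $y\in U(\xi)$ if $|F(y,\xi)|\le\|F\|$ for all $F\in L\otimes L$. This is the same as $|F(y)|\le\|F\|$ on $L\otimes E$.

Tubes arise as follows. Let $E/\hat L$ be pure, and let $E\mathbb K$ be the compositum given by the tensor norm. For a norm on $L\otimes E$, restriction to $L\otimes\hat L$ commutes with base change to $\mathbb K$. So condition (2) can be checked over $E\mathbb K$.

In particular, let $\xi$ be a pure point over $E$, with $E\mathbb K$ Abhyankar and $\operatorname{gr}\xi(L)\subset\operatorname{gr}\hat L$. Then $\|\cdot\|_{\xi,\rho}$ restricts to a tube, by 1.2.1(3) and 1.2.4. When $\xi$ is the generic point of $U$, we call this tube $U^\rho$. We put $U^0=U$. The norm $U^\rho(\xi)$ depends only on the norm $U(\xi)$.

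**Lemma 3.1.2.** *If $d(\xi,\xi')\le\rho$, then $U^\rho(\xi)=U^\rho(\xi')$.*

*Proof.* We may take $\xi=x$. Let $\eta$ be generic in $U(x)$ over the field of both points. Apply 1.2.2 to the point $x$ over $\mathbb K(\eta)$. It gives a Taylor embedding taking $x$ to $\xi'$, and $\eta$ to some $\eta'$ with $d(\eta,\eta')\le\rho$. The pair $(\eta',\xi')$ induces $U$, so the ball of radius $\rho$ around $\eta'$ lies in $U^\rho(\xi')$. This is also the ball around $\eta$. We conclude by symmetry. ∎

### 3.2. Generalities on models

Let $\mathcal R(U)$ be the reduction of $L\otimes\mathbb K$ for the norm $U(x)$. It is a geometrically integral $\tilde{\mathbb K}$-algebra.

Let $V\ni1$ be a finite-dimensional $k$-subspace of $L$, and let $e$ be an orthonormal basis of $V\otimes\mathbb K$. The *model* $\mathfrak X_V=\operatorname{Spec}O_{\mathbb K}[e]$ is flat and finitely presented. Its formation commutes with base change.

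The valuation ring of $U(x)$ is essentially étale over a Gauss valuation ring. For large $V$ it is therefore the local ring of $\mathfrak X_V$ at $\bar\eta$, and $\mathfrak X_V$ is smooth there. We always take $V$ this large. A point of the special fibre is *good* if it is smooth and is a specialization of $\bar\eta$.

**Lemma 3.2.1.**

1. *An integral point of $\mathfrak X_V$ with good reduction is a point of $L$ lying in $U(x)$. Its residue class is an open polydisc on which $\sup|F|=\|F\|$. Any two points of this class have distance less than $1$.*
2. *The generic point of $U(x)$ has good reduction in the models of $U^\rho(x)$.*

*Proof.* The preimage of an affine open set of good points is an affinoid with smooth, geometrically integral reduction. Its spectral norm is $U(x)$. By 3.1.1(3), each nonzero $a\in k[V]$ has constant absolute value $|a|$ on it. A nonzero function on the reduction stays nonzero in a completed local ring. Together with the Schwarz lemma, this gives (1).

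For (2), apply to $\mathbb K(\eta)$ the generic Taylor embedding $\iota$ of radius $\rho$. It takes the pair $(U^\rho(x),\eta)$ to $(U^\rho(\iota x),\iota\eta)$. Now $U^\rho(\iota x)=U^\rho(x)$ by 3.1.2, and $\iota\eta$ is generic in it over $\mathbb K$. ∎

The closure of $\bar\eta$ in a model of $U^\rho$ has dimension equal to the transcendence degree of the image of $\mathcal R(U^\rho)\to\mathcal R(U)$. This does not increase with $\rho$. Its value for $\rho$ near $1$ is the *rank* $m(U)$. By (1.2.3), $m(U^\rho)=m(U)$.

**Lemma 3.2.2.** *Let $U,W$ be tubes and let $\zeta$ be the generic point of $U(\xi)$. If $(\zeta,x)$ induces $W$, then $m(U)\le m(W)$. If equality holds, then $U^\rho(\xi)=W^\rho(x)$ for $\rho$ near $1$.*

*Proof.* Work over an ultrapower $E$ of the field of $\xi$ and $x$, and take $\rho$ near $1$. In a model of $W^\rho(x)$ over $E$, let $J$ be the closure of $\bar\zeta$. Let $I\supset J$ be the closure of the reduction of the generic point of $W(x)$. Then $\dim I=m(W)$, and $\bar\zeta$ is good by 3.2.1(2).

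Choose a second generic point $\zeta'$ of $U(\xi)$ whose reduction for $U(\xi)$ is an independent conjugate of that of $\zeta$ over $\tilde E(J)$. By 3.2.1(1), $d(\zeta,\zeta')<1$. So $\zeta$ and $\zeta'$ have the same reduction for $U^{\rho'}(\xi)$ when $\rho'$ is near $1$. That reduction is therefore algebraic over $\tilde E(J)$. Hence $m(U)\le\dim J\le\dim I$.

If $J=I$, some generic point of $W(x)$ has the same reduction as $\zeta$. It is at distance less than $1$ from $\zeta$, so large balls around the two points coincide. ∎

### 3.3. Groupoids

**Definition 3.3.1.** A tube $\mathcal T$ is a *groupoid* if $x\in\mathcal T(x)$ and $\mathcal T(\eta)=\mathcal T(x)$ for the generic point $\eta$ of $\mathcal T(x)$.

By 3.1.2, each $\mathcal T^\rho$ is then a groupoid.

**Lemma 3.3.2.** *If $\mathcal T$ is a groupoid and $y\in\mathcal T(\xi)$, then $\mathcal T(y)=\mathcal T(\xi)$.*

*Proof.* Let $\eta,\eta'$ be independent generic points of $\mathcal T(\xi)$. For $F\in L\otimes L$ we have $|F(\eta',y)|\le|F(\eta',\eta)|=\|F\|$. So the norm $\mathcal T(\xi)$ is at most $\mathcal T(y)$. On each $V\otimes E$, both are base changes of one norm on $V\otimes\hat L$. They therefore agree on $\det V$, and so they are equal. ∎

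**Lemma 3.3.3.** *Let $W,W'$ be tubes and let $\eta$ be the generic point of $W(x)$. If $W(\eta)=W'(x)$, there is a groupoid $\mathcal T$ with $\mathcal T(\eta)=W(x)$.*

*Proof.* Let $M$ be the fraction field of $L\otimes L$, valued by $W$. It is nondegenerate, because $\mathbb K(\eta)$ has a $p$-basis of $2n$ elements and is generated by $M$ and by $p$-th powers. The basic field $M^*$ is separable over both copies of $\mathbb K$. Let $u_1,u_2$ be $p$-bases of these copies. Let $\delta\ne0$ be the absolute value of the Jacobian of $(u_1,u_2)$ with respect to a $p$-basis of $M^*$.

For a point $(a,b)$ of $M$, put
$$\beta(a,b)=\{a':d((a',b),(a,b))<1\},\qquad\alpha(a,b)=\{b':d((a,b'),(a,b))<1\}.$$
Complete $u_2$ to a $p$-basis of $M^*$ and apply 1.2.2 to $M$. We find that $\beta(a,b)$ is the injective image of an open unit $n$-polydisc in the Taylor polydisc around $a$. The Jacobian at the origin has absolute value $\delta$. The same holds for $\alpha(a,b)$ around $b$.

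The set $\beta(\eta,x)$ is the residue class of $\eta$ in $W(x)$. Indeed, this class consists of the images of $\eta$ under the Taylor embeddings of $\mathbb K(\eta)$ which fix $\mathbb K$. Let $\zeta$ be generic in $W(\eta)$. By hypothesis $\eta$ and $\zeta$ are independent over $\mathbb K$, so these embeddings extend to Taylor embeddings fixing $\zeta$. Thus $\beta(\eta,x)\subset\alpha(\zeta,\eta)$.

This inclusion is a self-map of the open unit polydisc with unit Jacobian. So it is an equality. Hence $W(x)$ is the supremum norm on $\alpha(\zeta,\eta)$, a description which does not involve $x$. By 1.1.2(2), $W(x)$ is defined over $\eta(\hat L)$, and this defines $\mathcal T$.

If $\eta'$ is an independent generic point of $W(x)$, then $(\eta',\eta)$ induces $\mathcal T$. The field $\mathbb K(\eta,\eta')$ is pure over $\eta$ and over $\eta'$. The other conditions of 3.1.1 and 3.3.1 follow from $\mathcal T(\eta')=W(x)=\mathcal T(\eta)$. ∎

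### 3.4. Tubes and unipotent groups

Let $F$ be a complete valued field and $F^+$ a spherically complete immediate extension. The usual descent formulas make $\operatorname{gr}(F^+\otimes_FF^+)$ a Hopf algebra over $\operatorname{gr}F=\operatorname{gr}F^+$. Call the corresponding group $\Pi_F$. For each normed $F$-space $W$, it acts on $\operatorname{gr}(W\otimes_FF^+)$, compatibly with tensor operations. The action is unitriangular with respect to any flag of $W$.

Over $\operatorname{gr}\Omega$ with $|\Omega^\times|=\mathbf R_{>0}$, graded objects are the same as ordinary objects over $\tilde\Omega$. We use this without comment.

**Lemma 3.4.1.** *The invariants of $\Pi_F$ in $\operatorname{gr}(W\otimes F^+)$ are $\operatorname{gr}W$. Every additive character of $\Pi_F$ is the class of some $c\otimes1-1\otimes c$.*

*Proof.* These statements say that the Amitsur complex stays exact in degrees $0$ and $1$ after applying $\operatorname{gr}$. Let $\alpha$ be a cochain with $\|\partial\alpha\|<t\|\alpha\|$, $t<1$. Choose an $F$-linear retraction onto $F$, of norm at most $1/t$, on the finite-dimensional subspace of $F^+$ involved. The homotopy it defines changes $\alpha$ by a term of smaller norm into an element of $W$, or into a coboundary. ∎

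**Proposition 3.4.2.** *If $B$ is an Abhyankar field over $\mathbb K$, every quotient of finite type of $\Pi_B$ is a split unipotent group.*

*Proof.* By 6.1, it suffices to show that characters $\chi_1,\dots,\chi_r$ satisfying an anisotropic system $P$ vanish. Represent $\chi_i$ by $c_i\otimes1-1\otimes c_i$, which has norm $\operatorname{dist}(c_i,B)$. Lift $P$ to $O_{B_0}$, where $B=\hat B_0$. Then $|P(c)-a|\le1$ for some vector $a$ over $B_0$.

A $p$-basis $u$ of $B_0$ as in 1.1 is also one of $B^+$. Take the components of $P(c)-a$ in the basis $u^I$, extract $p$-th roots, and use anisotropy to solve for $c$. We obtain
$$|c-\mathcal Lc-b|\le1.$$
Here $b\in B_0^r$, and $\mathcal L$ is additive, preserves $B_0^r$, and satisfies $\mathcal L(\lambda^pz)=\lambda\mathcal L(z)$ and $|\mathcal Lz|\le|z|^{1/p}$.

Write $B_0^r=\mathbb K(Z)^N$. There are $\Delta\in\mathbb K[Z]$ and $d_0$ such that $\mathcal L$ maps polynomial vectors of degree at most $d$ to $\Delta^{-1}$ times polynomial vectors of degree at most $d/p+d_0$. For suitable $\Delta$ and large $d$, the space $W=\Delta^{-p}\,\mathbb K[Z]^N_{\le d}$ contains $b$ and is stable under $\mathcal L$.

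The space $W$ is finite-dimensional over $\mathbb K$, hence spherically complete. Let $w\in W$ be nearest to $c$. Then
$$|c-w|\le|c-\mathcal Lw-b|\le\max(1,|c-w|^{1/p}).$$
So $|c-w|\le1$. As $B^+/B$ is immediate, $\operatorname{dist}(c_i,B)<1$. That is, $\chi_i=0$. ∎

If $K/L$ is finite and purely inseparable, we extend each $U(\xi)$ to $K\otimes E=K\otimes_L(L\otimes E)$ by the tensor norm.

**Proposition 3.4.3.** *Let $\mathcal T$ be a groupoid, $Y=\operatorname{Spec}\mathcal R(\mathcal T)$ and $Y_\rho=\operatorname{Spec}\mathcal R(\mathcal T^\rho)$. Over an extension of $\tilde{\mathbb K}$ there is a pro-unipotent group $\mathcal G$ with the following properties.*

1. *It acts on the reduction of $K\otimes\mathbb K$ for every $K$ as above, and on the special fibres of the models. The action is unitriangular for every flag of $k$-subspaces of $K$.*
2. *$Y$ is a homogeneous space of $\mathcal G$.*
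3. *There is a homomorphism $\mathcal G\to\mathcal G_\rho$ to the group of $\mathcal T^\rho$, compatible with the actions. The scheme-theoretic fibre of $Y\to Y_\rho$ through $\bar x$ is an orbit of its kernel.*

*Moreover $Y$ is smooth of finite type. For large $V$, the inequalities $|e_i|\le1$ define $\mathcal T(x)$, which is an affinoid with reduction $Y$.*

*Proof.* Put $L^+=\hat L^+$. Norm $L^+\otimes_kL^+$ by base change of $\mathcal T$ on both sides, and let $\mathcal H$ be its graded ring. The two $\operatorname{gr}L$-structures on $\mathcal H$ agree, by 3.1.1(3) and because $x\in\mathcal T(x)$. The two conditions of 3.3.1 show that $a\otimes b\mapsto ab$ and $a\otimes b\mapsto(a\otimes1)\otimes(1\otimes b)$ do not increase norms. So $\mathcal H$ is a bialgebra.

The same formula defines coactions on $\operatorname{gr}(V\otimes L^+)$ for $k$-subspaces $V$ of $K$ or of $L^+$, and on their tensor constructions. These coactions are unitriangular, and $\mathcal H$ is a union of such comodules. Hence $\mathcal G=\operatorname{Spec}\mathcal H$ is a pro-unipotent group satisfying (1).

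There is a natural map $\Pi_{\hat L}\to\mathcal G$. By 3.4.1, the functions on $\mathcal G$ which are left invariant under $\Pi_{\hat L}$ form $\operatorname{gr}(L\otimes L^+)$. Quotients of unipotent groups by subgroups are affine. So $Y=\Pi_{\hat L}\backslash\mathcal G$ is a limit of homogeneous spaces of finite type. The transition maps are faithfully flat and eventually birational, hence eventually isomorphisms. This gives (2), and $Y$ is smooth because it is geometrically reduced. Since also $Y_\rho=\Pi_{\hat L}\backslash\mathcal G_\rho$, we get (3).

For large $V$, $Y$ is closed in the special fibre of $\mathfrak X_V$. By homogeneity it consists of good points, so it is also open. Approximate the corresponding idempotent by an element of $k[V]\otimes\mathbb K$, and enlarge $V$ accordingly. The inequalities $|e_i|\le1$ then exclude the other components. ∎

## 4. Tubes and $p$-th roots

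### 4.1. Statement and notation

**Proposition 4.1.1.** *Let $L$ be neither Abhyankar nor degenerate, and let $K=L(f^{1/p})$ with $f\notin L^p$. If $L$ has property LU, then $K$ is mobile.*

Throughout this section we assume that $K$ is not mobile. Put $\mu=\operatorname{dist}(f,L^p)>0$. If $y$ is a pure point of $L$ over $E$, its extension to $K$ is a pure point over $E'=E(y(f)^{1/p})$.

**Lemma 4.1.2.** *Let $\phi:L\to E'\langle s\rangle$ be a disc centred at such a point $y$. If $\phi(f)$ is at distance less than $\mu$ from $E'\langle s\rangle^p$, then $\phi$ is interior.*

*Proof.* Write $\phi(f)=h^p+\varepsilon$ with $\|\varepsilon\|<t\mu$, $t<1$, and $\varepsilon(0)=0$. Take $t$-coordinates with $z_1\in f+L^p$, and put $T=(-\varepsilon,0,\dots,0)$. Then $\phi_T(f)$ is a $p$-th power, so $\phi_T$ extends to a disc of $K$ with pure centre. That disc is interior, and $d(\phi,\phi_T)<1$. ∎

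Let $U$ be a tube. Choose a large finite-dimensional $V\subset K$, with a full flag passing through $k$ and $V\cap L$. Let $e$ be an adapted orthonormal basis of $V\otimes\mathbb K$. Let $\mathbf N$ be the group of unitriangular changes of this basis.

Take $d$ so large that the ideals of $\mathfrak X_V$ and $\mathfrak X_{V\cap L}$ are generated in degree at most $d$. Consider the kernels of $\operatorname{Sym}^dV\to K$ and $\operatorname{Sym}^d(V\cap L)\to L$. Let $\nu$ be the pair of their Plücker vectors, each normalized to norm $1$.

Let $G\subset\mathbf N$ be the stabilizer of $\bar\nu$, a group scheme over $\tilde{\mathbb K}$. It acts on both special fibres. Let $G_s$ be its largest split subgroup (Section 6). As a variety, $G_s$ is an affine space.

For a groupoid, let $\hat Y\to Y$ be the spectrum of the reduction of $K\otimes\mathbb K$. The tautological point of $K$ gives a point $\hat x$ of $\hat Y$ over $\widetilde{K^*}$.

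**Lemma 4.1.3.**

1. *For any tube $U$ and $\rho$ near $1$, the group $G_s$ fixes the image of $\mathcal R(U^\rho)$ in the fraction field of $\mathcal R(U)$.*
2. *For a groupoid, $\hat Y$ is finite over $Y$. Let $\mathbf A^a\to\hat Y$ be a map over $\widetilde{K^*}$ sending $0$ to $\hat x$. Its projection to $Y$ lifts to an interior disc centred at $x$.*

*Proof.* (1) Let $E=\mathbb K(\eta)$. The $G_s$-orbit of $\bar\eta$ consists of good points. By smoothness, the orbit map lifts to a disc $\phi$ centred at $\eta$. Since $\eta$ is separable, we can write $f=g^p+c^pf_1$ in the fraction field of $L\otimes\mathbb K$, with $c\in\mathbb K$, $|c|^p=\mu$ and $|f_1|=1$.

The group also acts on the special fibre for $K$, whose function field at the generic point contains $\bar f_1^{1/p}$. So the reduction of $\phi(f_1)$ is a $p$-th power in $\tilde E'(s)$. Thus $\phi(f)$ is at distance less than $\mu$ from the $p$-th powers of $E'(s)_1$. The same then holds in $E'\langle s\rangle$, since both rings have the same orthonormal basis over their $p$-th powers. By 4.1.2, $\phi$ is interior, and (1.2.3) gives the claim.

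(2) The unit ball of the affinoid algebra of $\mathcal T(x)$ is formally smooth over $O_{\mathbb K}$. So it is finite projective over its ring of $p$-th powers, which is a direct summand. We can therefore take $g,f_1$ in $L\otimes\mathbb K$, and $\hat Y$ is given by $w^p=\bar f_1$. Lift the map to $Y$ by smoothness and apply 4.1.2. ∎

### 4.2. Rigidity and finiteness

Enumerate the nonzero elements of $L\otimes L$ as $F_1,F_2,\dots$. Let $\xi$ be a point over $E$, and let $y:L\to E$ be a $k$-embedding, not necessarily isometric. We say that $y$ is *$j$-close* to $\mathcal T(\xi)$ if
$$|F_i(y,\xi)|\le(1+1/j)\|F_i\|\qquad\text{for }i\le j.$$
If $y_j$ is $j$-close to $\mathcal T(\xi_j)$ for all $j$, then in the ultraproduct $y$ is a point of $\mathcal T(\xi)$.

**Lemma 4.2.1.** *For every groupoid $\mathcal T$ there are $j$ and $\rho<1$ with the following property. If $\xi$ is a separable point, and a point $y$ over the same field is $j$-close to $\mathcal T(\xi)$, then $y\in\mathcal T^\rho(\xi)$.*

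*Proof.* By 4.1.3(2), the orbit map $G_s\to Y$ of $\bar x$ lifts to an interior disc $\psi=x_{T(s)}$. We may truncate $T$ to a polynomial. Then $\psi$ converges on a polydisc of radius greater than $1$, with values at distance at most some $\rho<1$ from $x$.

Suppose that for this $\rho$ there is a counterexample $(\xi_j,y_j)$ over $E_j$ for each $j$. Passing to ultrapowers, we may assume that $\xi_j=x$ and that $E_j$ is spherically complete and separable over $\mathbb K$.

On $V\otimes E_j$, the norms $\mathcal T(x)$ and $\mathcal T(y_j)$ are base changes of the same norm. So they agree on all tensors defined over $k$. Hence $\mathcal T(y_j)$ has an orthonormal basis $e_j=g_je$ with $g_j\in\mathbf N(E_j)$, and $g_j\nu$ is integral. In the ultraproduct $E$ we have $\mathcal T(y)=\mathcal T(x)$, by 3.3.2. Comparing with $t$-orthogonal bases of $V\otimes\hat L$ shows that $\lim|g_j|\le1$.

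The image $O'$ of $\prod O_{E_j}$ in $\tilde E$ is a valuation ring, of arbitrary rank. It contains $\tilde{\mathbb K}$. Its residue field is the ultraproduct of the $\tilde E_j$, which is separable over $\tilde{\mathbb K}$. The vector $\bar g\bar\nu$ has entries in $O'$. By 6.2, $\bar g=b\gamma$ with $b\in\mathbf N(O')$ and $\gamma\in G_s(\tilde E)$.

Let $(s_j)$ represent the coordinates of $\gamma^{-1}$. The $e_j$-coordinates of $\psi(s_j)$ reduce to $b\bar x$, which has entries in $O'$. So they are integral for almost all $j$. By 3.4.3, $\psi(s_j)\in\mathcal T(y_j)$. By 3.3.2 and 3.1.2, $y_j\in\mathcal T^\rho(\psi(s_j))=\mathcal T^\rho(x)$. This is a contradiction. ∎

**Lemma 4.2.2.** *For every groupoid $\mathcal T$ there is $0<\rho_0<1$ with the following property. Let $E$ be spherically complete with value group $\mathbf R_{>0}$. Let $\xi$ be a point over an extension of $E$, such that all the norms $\mathcal T^\rho(\xi)$, $0\le\rho<1$, are defined over $E$. If a point $y$ over $E$ lies in one of them, then some point of $\mathcal T^{\rho_0}(\xi)$ over $E$ is at distance less than $1$ from $y$.*

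*Proof.* Let $I_\rho\subset Y_\rho$ and $\hat I_\rho\subset\hat Y_\rho$ be the scheme-theoretic images of $Y$ and $\hat Y$. We first show that $I_{\rho_0}\to I_\rho$ is an isomorphism for some $\rho_0$ and all $\rho\ge\rho_0$.

Let $G'\subset\mathbf N$ be the group of those automorphisms of $\hat Y$ which descend to $Y$ and to all the $I_\rho$ and $\hat I_\rho$. Let $H_\rho$ be the kernel of its action on $\hat I_\rho$. By 3.4.3, $G'$ is transitive on $Y$, and the fibre of $Y\to I_\rho$ through $\bar x$ is $H_\rho\bar x$.

Let $Z$ be the closure of the increasing union of the $H_\rho$. By 6.3, we can choose $\rho_0$ so that $Z/H_{\rho_0}$ is split. We also require $\dim I_{\rho_0}=m(\mathcal T)$.

Apply 4.1.3(2) to the orbit of $\hat x$ under $Z/H_{\rho_0}$ in $\hat I_{\rho_0}\subset\hat Y_{\rho_0}$. By (1.2.3), this orbit is contracted in $I_\rho$ for $\rho$ near $1$. The map $I_{\rho_0}\to I_\rho$ has finite fibres, so $Z$ fixes $\bar x$ in $I_{\rho_0}$. The stabilizers of $\bar x$ in $I_{\rho_0}$ and in each later $I_\rho$ therefore agree, as claimed.

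Now take $\rho'>\max(\rho,\rho_0)$, where $y\in\mathcal T^\rho(\xi)$. By (1.2.3), $Y_\rho$ maps into $I_{\rho'}$. These facts hold for the reductions of the norms over $E$, since they can be checked after a field extension. So $y$ reduces to an $\tilde E$-point of $I_{\rho'}$, which comes from an $\tilde E$-point of $I_{\rho_0}\subset Y_{\rho_0}$. Lift it by smoothness and apply 3.2.1(1) to $\mathcal T^{\rho'}$. ∎

**Lemma 4.2.3.** *Let $U$ be a tube and $\xi$ a separable point over $E$. Suppose that $E$ is separable over an Abhyankar field $B$ over $\mathbb K$, and that all $U^\rho(\xi)$, $0\le\rho<1$, are defined over $B$. Then, for $\rho$ near $1$, the restriction of $U^\rho(\xi)$ to $L\otimes\mathbb K$ has residual transcendence degree $n$.*

*Proof.* By 1.1.2(1), we may enlarge $E$ separably so that it contains $B^+$, and then pass to its ultrapower. The group $\Pi_B$ acts on the reduction of $K\otimes B^+$, preserving the flag and $\bar\nu$. Its image is split by 3.4.2, so over $\tilde E$ it lies in $G_s$. Fix $\rho$ as in 4.1.3(1). Then $\Pi_B$ acts trivially on the image of the reduction for $U^\rho(\xi)$ in the reduction for $U(\xi)$.

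Let $V'\subset L$ be large for $U^\rho$, and let $\eta$ be the generic point of $U(\xi)$. Evaluation at $\eta$ is a linear form on $V'\otimes E$ of norm at most $1$ for $U^\rho(\xi)$. Its reduction factors through the image just considered. Apply 3.4.1 to the dual of $V'\otimes B$. We get $B$-rational forms $\ell_i$ of norm at most $1$ and elements $c_i\in O_{E(\eta)}$ with
$$\Big\|\operatorname{ev}_\eta-\sum c_i\ell_i\Big\|=\epsilon<1.$$
Only the residues of the $c_i$ matter. They generate a separable extension of $\tilde B$. So we can take the $c_i$ in an Abhyankar subfield $B_1\supset B$ of $E(\eta)$.

By 3.2.1, the residue class of $\eta$ for $U^\rho(\xi)$ is an open polydisc. From a $t$-orthogonal basis of $V'\otimes B$ of norm $1$, we can pick $n$ functions whose Jacobian at $\eta$ has absolute value at least $t^n$. Take $t^{2n}>\epsilon$. Hensel's lemma gives a point $\xi'$ of the class at which these functions are étale and take the values prescribed by $\sum c_i\ell_i$.

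The point $\xi'$ is defined over a finite extension of $B_1$ in $E(\eta)$, which is Abhyankar. Since $d(\xi',\eta)<1$, it is separable. Also $U^{\rho'}(\xi)$ is induced by $\|\cdot\|_{\xi',\rho'}$ for $\rho'$ near $1$. We conclude by 1.2.4. ∎

**Corollary 4.2.4.** *The maximal rank of a tube is attained by a groupoid.*

*Proof.* Let $W$ have maximal rank and generic point $\eta$. Apply 4.2.3 with $B=E=\mathbb K(\eta)$. For $\rho$ near $1$, the generic point of $W^\rho(\eta)$, paired with $x$, induces a tube $W'$. By 3.2.2 and maximality, $W^{\rho'}(\eta)=W'^{\rho'}(x)$ for $\rho'$ near $1$. By 3.1.2 we may replace $\eta$ by the generic point of $W^{\rho'}(x)$. Now apply 3.3.3. ∎

### 4.3. Proof of Proposition 4.1.1

*Choice of constants.* Start from a groupoid of maximal rank, and let $\mathcal T$ be its enlargement given by 4.2.2. Let $j_1$ and $\mathcal T_1=\mathcal T^{\rho_1}$ be given by 4.2.1 for $\mathcal T$. Let $\mathcal T_2$ be the enlargement of $\mathcal T_1$ given by 4.2.2. Let $j_2$ be given by 4.2.1 for $\mathcal T_2$.

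By taking ultraproducts and using 3.3.2, we find $j$ such that the following hold whenever $y$ is $j$-close to $\mathcal T(\xi)$.

* (a) If $y$ is also $j$-close to $\mathcal T(\xi')$, then $\xi'$ is $j_1$-close to $\mathcal T(\xi)$.
* (b) If $\xi'\in\mathcal T_2(\xi)$, then $y$ is $j_2$-close to $\mathcal T_2(\xi')$.
* (c) We have $|y(a)-\xi(a)|<|a|$ for $a\in S_0$.

Next there is a finite set $S\supset S_0$ in $L^\times$ with the following property.

* (d) Let $\xi'$ be a separable point over $E$. Let $y:L\to E$ be $j_2$-close to $\mathcal T_2(\xi')$, with $|y(a)|=|a|$ on $S$. Then $y$ is $(j+1)$-close to $\mathcal T(\xi'')$ for some point $\xi''$ over $E$ with $d(\xi',\xi'')<1$.

Indeed, take an ultraproduct of counterexamples as $S$ exhausts $L^\times$. There $y$ is a point. By 4.2.1 and 3.3.2, $\xi'$ lies in some $\mathcal T^\rho(y)$. By 4.2.2 and the choice of $\mathcal T$, some $\xi''=\xi'_T$ lies in $\mathcal T(y)$. So $y\in\mathcal T(\xi'')$. Representatives of $T$ give a contradiction.

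*The path.* By LU, take a chart in which $S$ is monomial. Complete its parameters to nonzero étale coordinates $z_1,\dots,z_n$. The substitution $z_i\mapsto z_i(1+s_i)$ maps the chart into $O_{\hat L}[[s]]$. For $r<1$ it gives an embedding
$$y_r:L\to F_r=\hat L(s)_r\subset B_r=\mathbb K(s)_r,$$
with $|y_r(a)-a|<|a|$ on $S$.

Call $r$ *admissible* if there are an extension $E$ of $B_r$ and a pure point $\xi$ over $E$ such that:

* $E$ is separable over $B_r$ and pure over $\hat L$;
* $y_r$ is $j$-close to $\mathcal T(\xi)$.

Small $r$ are admissible, with $\xi=x$. By ultraproducts, a limit $0<r<1$ of admissible radii is admissible.

Let $r$ be admissible. Take two conjugates $\xi,\xi'$ over $F_r$ in a common extension as in 1.1.2. By (a) and 4.2.1, $\xi'\in\mathcal T_1(\xi)$. So 3.3.2 and 1.1.2(2) show that
$$\text{all the norms }\mathcal T_1^\rho(\xi)\text{ are defined over }F_r.\tag{4.3.1}$$

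*An admissible $r<1$ can be increased.* By (4.3.1), 4.2.3 and (c), the generic point of $\mathcal T_1^\rho(\xi)$, paired with $x$, induces a tube $W$ for $\rho$ near $1$. The rank of $\mathcal T$ is maximal. So 3.2.2 gives $\mathcal T_1^{\rho'}(\xi)=W^{\rho'}(x)$ for $\rho'$ near $1$.

Let $x'$ be the generic point of $W^{\rho'}(x)$. Put $\mathbb K'=\mathbb K(x')$ and $E_1=(\mathbb K'(s)_r)^*$. We compare $E_1$ and $E$ in any common extension over $B_r$. By (4.3.1) and 4.2.2, there is a point $\xi'\in\mathcal T_2(\xi)$ over $E_1$ with $d(\xi',x')<1$. It is pure by 1.2.1(3).

By (b) and (d), $y_r$ is $(j+1)$-close to $\mathcal T(x'_T)$ for some $T\in E_1^n$. So the finitely many inequalities defining $j$-closeness are strict. They remain true when $T$ is replaced by a suitable tuple of rational functions of $s$ over $\mathbb K'$. They also remain true when $r$ is then increased slightly to $r'$. Thus $r'$ is admissible, with the point $x'_T$ over $\mathbb K'(s)_{r'}$.

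*The boundary.* We conclude that admissible radii tend to $1$. Their ultraproduct gives a field $E$, separable over $\mathbb K(s)_1$, a pure point $\xi$ over $E$, and an embedding $y_1$ which is $j$-close to $\mathcal T(\xi)$.

Let $F_1$ be the completion of $y_1(L)$, and let $B_1=F_1\mathbb K$. Then $B_1$ is finite étale over $\mathbb K(s)_1$, with the same $p$-basis. So $B_1$ is Abhyankar and $E/B_1$ is separable. The elements $y_1(z_i)=z_i(1+s_i)$ form a $p$-basis of $F_1$ whose monomials are orthogonal over $E^p$. So $E/F_1$ is separable too.

Hence (4.3.1) holds for $r=1$. By 4.2.3, the restriction of $\mathcal T_1^\rho(\xi)$ to $L\otimes\mathbb K$ has residual transcendence degree $n$.

We compute this degree in another way. We may adjoin $\bar k$ to all the fields. The ring $\operatorname{gr}F_1\otimes_{\bar k}\operatorname{gr}\mathbb K$ is then a domain. It is algebraic over the subring generated by $\operatorname{gr}\mathbb K$ and the leading forms of the $y_1(z_i)$. That subring injects into $\operatorname{gr}B_1$. So $F_1\otimes_{\bar k}\mathbb K\to B_1$ is isometric.

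By (4.3.1), our norm on $L\otimes\mathbb K$ is therefore the tensor product of the two absolute values. Its residual transcendence degree is the size of $S_0$. So $L$ is Abhyankar, contrary to hypothesis. ∎

## 5. Proof of the main theorem

In 5.1 to 5.3, $L$ is not Abhyankar, and is either degenerate or mobile. Let $A$ be a finitely generated algebra with fraction field $L$. We localize it freely. We assume that it has a unit of absolute value less than $1$.

### 5.1. Geometric prologue

**Lemma 5.1.1.** *After localizing $A$, there are a finite tuple $s$, a real number $r$ with no positive power in $|L^\times|$, and an automorphism $\gamma$ of $A[[s]]$ over $k[[s]]$, equal to the identity modulo $s$, with the following properties.*

1. *Writing $\gamma(a)=\sum a_Js^J$, the formula $w(a)=\max|a_J|r^{|J|}$ defines a nondegenerate absolute value on $L$, different from the given one.*
2. *The map $\gamma$ induces an isometric automorphism of $\hat A_w\langle s/r\rangle$, where $\hat A_w$ is the completion for $w$.*

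*Proof.* If $L$ is degenerate, choose étale coordinates $z$. Take for $\gamma$ the translation $z\mapsto z+s$, and take $r$ small. The $\partial/\partial z_i$ are bounded for $w$, so $w$ is nondegenerate. The rest is clear. Suppose now that $L$ is mobile.

*A disc over $L$.* Let $A\supset S_0$ be étale over $k[z]$, where $z$ are $t$-coordinates. Take a critical disc $\phi$ in one variable with pure centre. By 1.2.1 we may assume that $\phi(z)$ is polynomial in $s$.

A section of an étale map over a compact subset of a Berkovich space extends to a neighbourhood [Ber93, §4.3]. So $\phi$ converges on $A$ at a slightly larger radius. It is not isometric there, since otherwise it would be interior. The hypotheses of 1.3.2 thus hold. They are open conditions on the coefficients of $\phi(z)$.

By purity, they hold for a map $\tau$ with $\tau(z)=z+\sum_{i\ge1} c_is^i$ and $c_i\in L^n$. Let $r_0$ be given by 1.3.2, and localize $A$ so that $c_i\in A^n$. Then $\tau$ is an automorphism of $A[[s]]$ and an isometric endomorphism of $\hat L\langle s/r_0\rangle$.

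*The group it generates.* Put $\gamma_m=\tau_{s_1}\circ\dots\circ\tau_{s_m}$, and view it as a point $\xi_m$ over $\hat L(s_1,\dots,s_m)_{r_0}$. This point is pure, as it is a limit of the interior points obtained at smaller radii. Let $U_m$ be the tube induced by $\|\cdot\|_{\xi_m,1/2}$.

The generic point of $U_m(\xi_{m'})$, paired with $x$, induces $U_{m+m'}$. By 3.2.2 the ranks increase and then stabilize. So $U_m^\rho(\xi_m)=U_{2m}^\rho(x)$ for some $m$ and $\rho$. As $x\in U_m(x)$, Lemmas 3.1.2, 3.3.3 and 3.3.2 show that $\mathcal T=U_m^\rho$ is a groupoid.

Since $\xi_1\in\mathcal T(x)$, the map $\tau\otimes1$ does not increase the norm $\mathcal T$. It acts on the first factor, so it commutes with the action of $\mathcal G$. The equivariant endomorphisms of a homogeneous space form the quotient of the normalizer of a stabilizer by that stabilizer. Hence $\tau$ induces a map $c:\mathbf A^1\to\Gamma$ to a unipotent algebraic group acting on $Y$. Here we rescale $s$, and work over the residue field of a large extension $\Omega$ of $\mathbb K$.

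For some power $q$ of $p$ we have $c^q=1$. By 3.2.1, the disc $\tau^q$ is interior. So $\tau^q$, and hence $\tau$, is an automorphism of $\hat L\langle s/r_0\rangle$.

Let $v$ be the given absolute value, viewed as a point of $(\operatorname{Spec}A)^{\rm an}$. Both $\tau$ and $\tau^{-1}$ are sections of étale maps over $\{v\}\times\{|s|\le r_0\}$. So they extend to analytic maps on a neighbourhood of this set.

*Invariance.* For $r>r_0$ near $r_0$, let $w_m(a)$ be the Gauss norm of $\gamma_m(a)$ at radius $r$. Choose $m$ as in 6.4. We claim that $w_{m+1}=w_m$ for $r$ near $r_0$. Clearly $w_m\le w_{m+1}$.

Suppose that the claim fails for $r_j\downarrow r_0$. Let $E$ be the ultraproduct of completed algebraic closures of the $\Omega(s_1,\dots,s_{m+1})_{r_j}$. Give $\tilde E$ the valuation ring $O'$, as in 4.2.1. The residues $\bar s_i$ are generic of a common size $\lambda>1$ for this valuation.

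By 6.4, their word of length $m+1$ equals a word of length $m$ in elements $\bar s'_i$ of size at most $\lambda$. Represent these by tuples $s'_j$ with $|s'_j|\le r_j$. The two words give points over $E$ with the same reduction in $Y$, hence at distance less than $1$.

Let $x'_j$ be the $A$-point whose image under $\gamma_m(s'_j)$ is the image of $x$ under $\gamma_{m+1}(s)$. Its limit $x'$ satisfies $d(x,x')<1$. So $x'=x_T$ in suitable coordinates. For almost all $j$, $x'_j$ then equals the point $x_{T_j}$ with the same coordinates, because these coordinates are étale. Thus $x'_j$ is isometric. Expanding $\gamma_m(a)$ at $(x'_j,s'_j)$ gives $w_{m+1}(a)\le w_m(a)$ for all $a$. This proves the claim.

Take $\gamma=\gamma_m$ and $w=w_m$, with $r$ as in the statement. The claim says that $\tau$ is isometric for $w$. Its formal inverse then has the same bounds on its coefficients, and converges because $w$ is near $v$. We have $w\ne v$ by the choice of $r_0$. Finally, $\gamma(z)$ has nonzero Jacobian for the bounded derivations $\partial/\partial z_i$ of $\hat L(s)_r$. So $w$ is nondegenerate. ∎

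### 5.2. A disc which meets a hypersurface

**Lemma 5.2.1.** *After localizing $A$, there are étale coordinates $g=u_1,u_2,\dots,u_n$ of $A$ such that $|\partial_g^{[j]}a|\,|g|^j\to0$ for all $a\in A$.*

*Proof.* Define $\deg a\in\mathbf Z$ by $w(a)\in|L^\times|\,r^{\deg a}$. It is non-negative on $A$ and not identically zero. Let $q$ be the largest power of $p$ dividing all degrees. Choose $g\in A$ of least degree among those whose degree is not divisible by $pq$. Then $|g|<w(g)$.

The absolute value $w$ agrees with $|\cdot|$ on $A^\times$, so its value group is dense. Let $z\in A^n$ be $t$-coordinates for $w$, and put $\epsilon=t^2$. View $\gamma$ as a point $y$ of $(L,w)$ over $E=\hat L(s)_r$. With $T_i=y(z_i)X_i$, put
$$\psi=y_T\circ\gamma^{-1}:A\to E\langle X/\epsilon\rangle.$$
Then $\psi|_{X=0}=x$ and $\|\psi(a)\|\le w(a)$. Let $Da\in E^n$ be the linear part of $\psi(a)$, divided by a scalar of absolute value $w(a)$. Expanding $y_T(z_i)=\psi(\gamma z_i)$ shows that the standard basis vectors are convergent $O_E$-linear combinations of vectors $Da$.

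We claim that $|Dg|\ge1$. Write $\gamma^{-1}g=g+\sum_{J\ne0}g_Js^J$. Finitely many terms have $w(g_J)r^{|J|}=w(g)$. Their coefficients $g_J$ have smaller degree than $g$, so their degrees are divisible by $pq$. The leading form of $g$ is therefore not in the graded field generated by theirs and by $p$-th powers.

This remains true in the separable extension $(L,w)^*$, which is basic. So that field has a derivation $\partial$ of norm at most $1$ with $w(\partial g)=w(g)$, and $w(\partial g_J)<w(g_J)$ for these $J$. On $L$ it has the form $\sum b_iz_i\,\partial/\partial z_i$ with $|b_i|\le1$. Pairing $Dg$ with $(b_i)$ in $E^*$ proves the claim.

By multilinearity there are $u_2,\dots,u_n\in A$ with $|\det(Dg,Du_2,\dots,Du_n)|\ge1$. By Hensel's lemma, the map $\psi(u)$ has an inverse on the polydisc of radii $\epsilon^{2n+1}w(u_i)$ around $x(u)$. The composite of $\psi$ with this inverse is the Taylor expansion in the coordinates $u$.

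So the Taylor series of the elements of $A$ converge on this polydisc. The series of the Jacobian of $u$ is invertible there, so we may invert that Jacobian in $A$. For $t$ near $1$ we have $\epsilon^{2n+1}w(g)>|g|$. ∎

### 5.3. The field $L$ has property LU

**Proposition 5.3.1.** *If property LU holds in transcendence degree $n-1$, then $L$ has property LU.*

*Proof.* Let $S\subset A\setminus0$ be finite. Localizing $A$ and enlarging $S$, we may assume that 5.2.1 holds. We may also assume that $S$ consists of units, generates $A$, and contains the elements that we inverted.

Put $\xi(a)=\sum_j\partial_g^{[j]}a\,(-g)^j$. This is a homomorphism $A\to\hat L$ which kills $g$ and fixes $u_2,\dots,u_n$. Let $A_0$ be its image. Its fraction field $F$ has transcendence degree $n-1$. With $a_j=\xi(\partial_g^{[j]}a)$, we get a homomorphism
$$A\to\hat L\langle\lambda\rangle,\qquad a(\lambda)=\sum a_jg^j\lambda^j,\qquad a(0)=\xi(a),\quad a(1)=a.$$
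For a unit $a$ the constant term dominates. In particular $F$ is nontrivially valued.

*Newton's method.* Write $A=k[u,\theta]/(P)$, with invertible Jacobian matrix $\partial P/\partial\theta$. Take a small $\epsilon\in F^\times$ and a long truncation $\theta^0\in F[g\lambda]$ of $\theta(\lambda)$. Put $\theta(\lambda)=\theta^0+\epsilon\Theta$. Multiply $P$ by a truncation of the inverse Jacobian matrix. We get equations
$$\Theta=Q(g\lambda,\Theta),\qquad a(\lambda)=\xi(a)\big(1+Q_a(g\lambda,\Theta)\big)\quad(a\in S).$$
Here $Q$ and the $Q_a$ are polynomials over $F$. All their terms $cg^i\lambda^i\Theta^I$ satisfy $|cg^i|<1$.

Choose a chart $R_0$ of $F$, adapted to $A_0$, in which the following are monomial: the nonzero coefficients of $Q$, the $Q_a$ and $\theta^0$; the elements $\epsilon,u_2,\dots,u_n$; and $\xi(S)$. Adaptedness involves only finitely many monomial elements $\xi(h)$ with $h\in A$. For each of them put
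$$h'=\sum_{i\le N}\partial_g^{[i]}h\,(-g)^i=\xi(h)+\sum_{j>N}n_jh_jg^j\in A,\qquad n_j\in\mathbf Z.$$

From now on we count $g$ among the monomials. Each $h(\lambda)$ is a polynomial in $\lambda$ and $\Theta$ whose coefficients are sums of finitely many fixed monomials $b$. Also $\Theta$ is a power series in the quantities $cg^i\lambda^i$.

Choose $N'$ so large that $|b\pi|<|\xi(h)|$ for every product $\pi$ of $N'$ of the $cg^i$. Then choose $N$ so large that every term of $h_jg^j$, $j>N$, contains more than $N'$ such factors.

*A chart of $LF$.* Adjoin $g$ to $R_0$ and make a toric modification. We get a chart $R_1$ of $F(g)$ whose maximal ideal contains all the $cg^i$ and all the $b\pi/\xi(h)$. Adjoining $\Theta(1)$ gives a chart $(R_2,\mathfrak m)$ of $LF$. It is étale over $R_1$, with the same completion.

The series above converge in this completion, after inverting the monomials. So the elements of $S$ are monomial in $R_2$, and $h'\in\xi(h)(1+\mathfrak m^2)$. Let $\mathcal M$ be the group generated by the elements of $A$ which are monomial in $R_2$. It contains $g$ and the $h'$. Hence $\mathcal M$ contains the parameters of $R_2$, after changing them by units. Moreover the local ring generated by $\mathcal M\cap R_2$ maps onto $R_2/\mathfrak m^2$.

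*Descent to $L$.* Choose finitely many elements of $\mathcal M\cap R_2$ which suffice for this surjectivity. Include the parameters and the unit parts of the elements of $S$. They generate an algebra with fraction field $L$. Let $R\subset R_2$ be the local ring of its normalization at the centre of the valuation.

The map $\hat R\to\hat R_2$ is surjective. The two rings have the same residue field, hence the same dimension. The ring $\hat R$ is a domain, because $R$ is normal and excellent. So the map is an isomorphism. Thus $R$ is regular and $R=R_2\cap L$. It is a chart adapted to $A$ in which $S$ is monomial. ∎

### 5.4. Conclusion

We show by induction on $n$ that every real valued function field $K$ has property LU. We may replace $k$ by its algebraic closure in $K$.

If $K$ is Abhyankar, take the ring given by (A). Its parameters have independent absolute values. So every nonzero element becomes monomial after a toric modification. Apply this to $S$, and to numerators and denominators in $A$ of the parameters and of generators of the ring. We get an adapted chart.

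If $K$ is degenerate and not Abhyankar, apply 5.3.1.

Otherwise, choose a subfield $F\supset S_0$ of transcendence degree $n-1$. Make a finite purely inseparable extension $F_1/F$ such that $K_1=KF_1$ is the function field of a smooth curve over $F_1$. The absolute value defines a point of type 1 or 4 on the associated analytic curve over $\hat F_1$. By (B), after enlarging $F_1$, this point lies in a disc over a finite extension of $\hat F_1$.

Change base to $\hat K_1$ and centre the disc at the tautological point. The resulting homomorphism is constant on $S_0$. It is not isometric, because the Gauss point of the disc has type 2 or 3. By 1.3.2, $K_1$ is mobile.

By Frobenius, $K_1^q$ is mobile too, and $K_1^q\subset K$ for a large power $q$ of $p$. Choose a tower
$$K_1^q=L_0\subset L_1\subset\dots\subset L_N=K$$
of purely inseparable extensions of degree $p$. None of these fields is Abhyankar or degenerate. If $L_i$ is mobile, it has property LU by 5.3.1, and then $L_{i+1}$ is mobile by 4.1.1. So $K$ is mobile, and has property LU.

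A last toric modification makes the exponents of the elements of $S\subset O$ non-negative. This proves 2.1.1 in rank one, and (C) gives it in every rank.

Finally let $k$ be uncountable. Descend a model of $K$ and the set $S$ to a countable perfect subfield $k_0$, and uniformize there. Near the centre, the model is smooth over $k_0$ and its parameters are étale coordinates. These properties survive base change to $k$. This proves Theorem 2.1.1. ∎

## 6. Reminders and complements on unipotent groups

Groups are unipotent group schemes of finite type over a field $\kappa$ of characteristic $p$, not necessarily smooth. We refer to [DG70, IV] for the following facts. Their homogeneous spaces are affine, and their orbits on affine schemes are closed. A commutative one embeds into a vector group exactly when its Verschiebung vanishes. A group is *split* if it is a successive extension of copies of $\mathbf G_a$. Quotients of split groups are split.

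An *anisotropic system* is a family of polynomials
$$P_j(y)=\sum_ia_{ji}y_i^p-\ell_j(y),$$
with $\ell_j$ linear, whose parts of degree $p$ have no nontrivial common zero over $\kappa$. Write $a_{ji}=\sum_Iu^Ia_{jiI}^p$ in a $p$-basis. The condition says that the matrix $(a_{jiI})$, with columns indexed by $i$, is injective. It therefore persists under separable extensions. An *anisotropic group* is the kernel of such a system.

Let $O'\supset\kappa$ be a valuation ring, of any rank, with residue field separable over $\kappa$. If $P(y)$ is integral, then so is $y$: otherwise divide by the $p$-th power of the largest coordinate and reduce. In particular, a map from an affine space to an anisotropic group is constant.

**Lemma 6.1.** *A group $G$ with no nontrivial anisotropic quotient is split.*

*Proof.* A subgroup of a vector group can be defined by equations of the above shape, by adding Frobenius powers as coordinates. Take as few coordinates as possible. If the system is not anisotropic, then after a linear change $y_1^p$ does not occur. If $y_1$ occurred, we could eliminate it. So the group contains $\mathbf G_a$. Induction on the dimension settles this case.

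If $G$ is commutative, the cokernel of its Verschiebung is thus split. The successive quotients of the Verschiebung filtration are quotients of Frobenius twists of this cokernel. So $G$ is split.

In general $G^{\rm ab}$ is split. Each quotient of the lower central series is generated by the image of a commutator map from a power of $G^{\rm ab}$. So it has no anisotropic quotient, and it is split. ∎

Taking kernels of anisotropic quotients repeatedly gives a chain
$$G=G_0\triangleright G_1\triangleright\dots\triangleright G_r=G_s$$
with anisotropic quotients and $G_s$ split. After any separable extension of $\kappa$, the group $G_s$ contains every split subgroup of $G$.

**Lemma 6.2.** *Let $G$ be the stabilizer of a vector $\nu$ in a representation of a unipotent group $\mathbf N$. Let $O'$ be as above, with fraction field $\kappa'$. If $g\in\mathbf N(\kappa')$ and $g\nu$ is integral, then $g\in\mathbf N(O')\,G_s(\kappa')$.*

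*Proof.* The orbit $\mathbf N/G$ is closed, so the image of $g$ in it is integral. Each map $\mathbf N/G_{i+1}\to\mathbf N/G_i$ is a torsor under an anisotropic group over an affine base. It is therefore given by equations $P(y)=a$, so integrality lifts. The torsor $\mathbf N\to\mathbf N/G_s$ is trivial. ∎

**Lemma 6.3.** *Let $(H_\rho)$ be an increasing family of normal subgroups of $Z$ with schematically dense union. Then $Z/H_\rho$ is split for large $\rho$.*

*Proof.* The module $M=\operatorname{Hom}(Z,\mathbf G_a)$ is generated under Frobenius by a finite-dimensional space $M_0$. Let $M_d$ be spanned by the $p^i$-th powers of its elements, $i\le d$. Frobenius induces surjections
$$\kappa\otimes_{\rm Frob}(M_d/M_{d-1})\to M_{d+1}/M_d.$$
For reasons of dimension, they are bijective for all $d$ at least some $d_0$.

Suppose that characters $\chi_i$ satisfy an anisotropic system, and that their largest degree is $d\ge d_0$. Then $\sum_ia_{ji}\otimes\bar\chi_i=0$ for all $j$. Applying a linear form on $M_d/M_{d-1}$ contradicts anisotropy. So all such characters lie in the finite-dimensional space $M_{d_0}$. For large $\rho$, no nonzero element of this space vanishes on $H_\rho$. Now apply 6.1. ∎

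**Lemma 6.4.** *Let $c:\mathbf A^1\to\Gamma$ be a map to a unipotent group with $c(0)=1$. There is $m$ with the following property. Let $\kappa'\supset\kappa$ be algebraically closed, with a valuation of any rank trivial on $\kappa$. Let $s\in\kappa'^{m+1}$ be generic of size $\lambda>1$, in the sense that $|F(s)|=\lambda^{\deg F}$ for all polynomials $F$ over $\kappa$. Then*
$$c(s_1)\cdots c(s_{m+1})=c(s'_1)\cdots c(s'_m)$$
*for some $s'\in\kappa'^m$ with $|s'_i|\le\lambda$.*

*Proof.* Replace $\Gamma$ by the subgroup generated by $c$. For a function $F$ on $\Gamma$, let $\deg_mF$ be the total degree of $F(c(s_1)\cdots c(s_m))$. It increases with $m$. It is bounded, as one sees in a unitriangular representation.

The limit defines a filtration compatible with the coproduct. Its graded ring $\mathcal B$ is a geometrically integral, connected graded Hopf algebra. The finitely generated graded Hopf subalgebras of $\mathcal B$ are smooth, so they are polynomial rings on at most $\dim\Gamma$ generators. A proper inclusion between two of them with equally many generators strictly lowers the product of the degrees. Hence $\mathcal B$ is finitely generated.

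The leading-form maps $\mathcal B\to\kappa[s_1,\dots,s_m]$ have decreasing prime kernels with zero intersection. So they are injective for large $m$, and then $\deg_m=\deg_{m+1}$. Generic words of lengths $m$ and $m+1$ thus induce the same valuation on $\kappa(\Gamma)$. So $s'$ exists in a valued extension of $\kappa'$. It then exists in $\kappa'$, by model completeness of algebraically closed valued fields. ∎
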